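\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ah}{\bar{\mathbf{a}}}
\newcommand{\Qh}{\mathsf{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ue}{\underline{e}}
\DeclareMathOperator*{\osc}{osc}

\title[The corrector of general i.i.d.\ conductances]{On the scaling limit of the corrector for general i.i.d.\ conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

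\begin{abstract}
We consider i.i.d.\ conductances on $\Z^d$, $d\ge2$, assuming only that the edges of positive conductance are supercritical. We first show that the corrector rescales to a generalized Gaussian free field (GFF). No ellipticity or moment condition is needed, so percolation clusters are covered. We then prove strict inequalities between the three parameters of the effective fluctuation tensor, valid for every non-deterministic law. They imply that the limit is never a classical GFF, in any direction, and that for $d\ge3$ it never has the Markov property. Gu and Mourrat obtained this conclusion for small ellipticity contrast.
\end{abstract}
\maketitle

\section{Introduction}

Place i.i.d.\ conductances on the edges of $\Z^d$. The corrector $\phi_\xi$ is the sublinear function that must be added to $x\mapsto\xi\cdot x$ to make it harmonic for this network. It governs the large-scale behavior of the associated elliptic equations and random walks. For supercritical Bernoulli percolation, Berger and Biskup \cite[Conjecture~5]{BB} predicted that it rescales to a Gaussian free field (GFF).

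For uniformly elliptic conductances, the scaling limit was found in \cite{MO,MN} when $d\ge3$ and the law is smooth enough, and in \cite{DGO} without these two restrictions; see \cite{AKM,GO15} for the continuum. It is a \emph{generalized} GFF, that is, a solution of
\begin{equation}\label{e.Phi}
-\nabla\cdot\ah\nabla\Phi_\xi=\nabla\cdot W_\xi ,
\end{equation}
where $\ah$ is the homogenized conductance and $W_\xi$ is a white noise vector field with some covariance matrix $\Qh_\xi$. The quadratic map $\xi\mapsto\Qh_\xi$ is called the effective fluctuation tensor. The field $\Phi_\xi$ is a classical GFF only if $\Qh_\xi$ is a multiple of the identity, and Gu and Mourrat \cite{GM} showed, for $d\ge3$, that otherwise it is not Markovian. They also expanded $\Qh_\xi$ in powers of the ellipticity contrast, for conductances that are smooth functions of Gaussian variables. From the expansion they deduced that $\Qh_\xi$ is not a multiple of the identity when the contrast is small \cite[Theorem~3.1]{GM}.

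\medskip

We prove that the same conclusion holds for \emph{every} non-deterministic law on $[0,\infty)$ with $\P[\a(e)>0]>p_c$, every $d\ge2$ and every $\xi\neq0$. There are two parts. In Section~\ref{s.homog}, we show that the corrector converges to \eqref{e.Phi} in this generality (Theorem~\ref{t.limit}). To our knowledge, this is new already for Bernoulli percolation. In Section~\ref{s.markov}, we show that
\[
[\Qh_\xi]_{ii}=\alpha\,\xi_i^2+\gamma\sum_{k\ne i}\xi_k^2,\qquad
[\Qh_\xi]_{ij}=(\beta+\gamma)\,\xi_i\xi_j\quad(i\ne j),
\]
with $\alpha>\beta>\gamma>0$ (Theorem~\ref{t.never}). Such a matrix is never a multiple of the identity. This answers the question of Berger and Biskup: for every $p\in(p_c,1)$, the scaling limit exists and is Gaussian, but it is not the classical GFF.

\medskip

Two remarks are in order. First, the inequalities do not come from an expansion. Increasing one conductance increases the energy, so the response of the network to one edge is a semi-definite matrix. The inequality $\beta\ge\gamma$ expresses the sign of its $2\times2$ minors.

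Second, the proof shows that $\nabla\phi_\xi$ has moments of all orders, however heavy the tails of the conductances at zero and at infinity. This contrasts with dimension one, where the integrability of the corrector is limited by that of the coefficients (see \cite{GQ}).

\section{Homogenization and scaling limit of the corrector}\label{s.homog}

Let $d\ge2$. Edges of $\Z^d$ are written $e=(\ue,\bar e)$, with $\bar e-\ue$ in the canonical basis $e_1,\dots,e_d$, and $e_k$ also denotes the edge $(0,e_k)$. We set $\nabla h(e)=h(\bar e)-h(\ue)$ and $\nabla_jh(x)=h(x+e_j)-h(x)$. Distances are taken in the supremum norm, $B_R(x)$ is the lattice box of radius $R$ centered at $x$, $B_R=B_R(0)$, and $\|\cdot\|_p$ is the norm of $L^p(\P)$. The conductances $\a(e)\in[0,\infty)$ are i.i.d., and our only assumption is
\begin{equation}\label{e.hyp}
\P[\a(e)>0]>p_c,
\end{equation}
where $p_c$ is the threshold for bond percolation on $\Z^d$. Constants may depend on $d$ and on the law of $\a(e)$.

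Edges of positive conductance are called \emph{open}, and $\cC$ is their unique infinite cluster. A function $h$ on $\cC$ is \emph{harmonic} at $x$ if $\sum_{y\sim x}\a(xy)(h(y)-h(x))=0$. We extend functions from $\cC$ to $\Z^d$ by averaging over the nearest points of $\cC$, and then to $\R^d$ as constants on the unit cubes centered at lattice points. A \emph{corrector} in the direction $\xi\in\R^d$ is a function $\phi_\xi$ on $\cC$ whose increments are shift-covariant functions of $\a$, and such that almost surely
\[
\ell_\xi(x):=\xi\cdot x+\phi_\xi(x)\ \text{ is harmonic on }\cC,\qquad \max_{B_R}|\phi_\xi|=o(R).
\]

We next describe the parameters of the limit. Put $\ell=(\ell_{e_1},\dots,\ell_{e_d})$. Let $u(e):=\nabla\ell(e)\in\R^d$ if both endpoints of $e$ are in $\cC$, and $u(e):=0$ otherwise. Let $(\a'(e))_e$ be an independent copy of the conductances. Once an edge $e$ is fixed, a prime marks objects computed after replacing the single value $\a(e)$ by $\a'(e)$. We write $F^e$ for $F'$ when the edge must be displayed. Give the edges independent uniform labels $U_e\in[0,1]$, and let $\E_e$ be the conditional expectation given all the labels and the conductances $\a(b)$ with $U_b\le U_e$. Define
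\[
H_e:=(\a(e)-\a'(e))\,u(e)\otimes u'(e),\qquad M_e:=\E_e[H_e],
\]
and define a scalar $\ah$ and a symmetric matrix $\Qh_\xi$ by
\begin{equation}\label{e.Q}
\ah:=\sum_{k=1}^d\E\big[\a(e_k)\,u_1(e_k)^2\big],\qquad
\eta\cdot\Qh_\xi\eta:=\sum_{k=1}^d\E\big[(\eta\cdot M_{e_k}\xi)^2\big].
\end{equation}
The solution of \eqref{e.Phi} is the centered Gaussian field such that
\begin{equation}\label{e.var}
\E[\Phi_\xi(f)^2]=\int\nabla\bar v\cdot\Qh_\xi\nabla\bar v,\qquad \bar v=(-\ah\Delta)^{-1}f,
\end{equation}
where we require $\int f=0$ if $d=2$. We write $C^\kappa_{\rm loc}$ for the local H\"older spaces of negative regularity, as in \cite{FM}.

\begin{thm}\label{t.limit}
Assume \eqref{e.hyp}, and let $\xi\in\R^d$.

\noindent(1) The corrector exists and is unique up to an additive constant, and $\nabla\phi_\xi(0)$ has moments of all orders. If $d\ge3$, the constant can be chosen so that $\phi_\xi$ is stationary and centered, with moments of all orders; we make this choice.

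\noindent(2) The quantities in \eqref{e.Q} are finite, and $\ah>0$. Let $\Phi^\eps_\xi:=\eps^{1-\frac d2}\phi_\xi(\cdot/\eps)$ and $\kappa<1-\frac d2$. As $\eps\to0$, $\nabla\Phi_\xi^\eps$ converges in law to $\nabla\Phi_\xi$ in $C^{\kappa-1}_{\rm loc}$. If $d\ge3$, then $\Phi^\eps_\xi$ converges in law to $\Phi_\xi$ in $C^\kappa_{\rm loc}$.
\end{thm}

Condition \eqref{e.hyp} is the one under which the quenched invariance principle is known \cite{ABDH}. Earlier quantitative results for degenerate conductances give bounds on the corrector under stronger assumptions. Armstrong and Dario \cite{AD} and Dario \cite{D} treat conductances in $\{0\}\cup[\lambda,1]$, with stretched exponential moments. Andres and Neukamm \cite{AN} and Gloria and Qi \cite{GQ} treat positive conductances such that $\a(e)$ and $\a(e)^{-1}$ have enough moments.

Several of our tools are borrowed. The use of an infinite cluster of well-behaved edges comes from \cite{BP,Mat,ABDH}. The moment bound combines a variance estimate, as in \cite{GO11}, with hole filling and a self-improving inequality, following the strategy of \cite{CGQ,GQ}. Applying a two-scale expansion to the derivative with respect to one conductance goes back to \cite{MO,DGO}. The martingale central limit theorem was used, together with a one-edge perturbation formula, in \cite{BSW}. We remove all conditions on the tails by grouping the badly behaved edges into finite cells, on which every cutoff function is taken to be constant.

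\subsection{Cells and energy estimates}
Given $0<\lambda<\Lambda<\infty$, call an edge \emph{regular} if $\a(e)\in[\lambda,\Lambda]$. If the regular edges have a unique infinite cluster $\cS$, we call \emph{cells} the connected components of the graph obtained from $\cC$ by deleting the edges, but not the vertices, of $\cS$. The following lemma is proved in Appendix~\ref{a.perco}.

\begin{lem}\label{l.geom}
There exist $\lambda,\Lambda$ for which $\cS$ exists almost surely, and a shift-covariant field $K:\Z^d\to[100,\infty)$, such that:
\begin{enumerate}
\item[(i)] $|K(x)-K(y)|\le|x-y|/100$;
\item[(ii)] $\operatorname{dist}(x,\cS)\le K(x)$, and any cell, finite open cluster or finite regular cluster containing $x$ has diameter at most $K(x)$;
\item[(iii)] if $n\ge K(x)$, any two points of $\cS\cap B_n(x)$ are joined in $\cS\cap B_{2n}(x)$;
\item[(iv)] there is a random variable $R_*\ge1$ such that $\sum_{B_{6R}}K^{6d^2}\le CR^d$ and $\max_{B_{6R}}K\le R/100$ for all $R\ge R_*$. Both $R_*$ and $K(0)$ have moments of all orders.
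\end{enumerate}
\end{lem}

Call a function on $\cC$ \emph{admissible} if it is harmonic at each vertex outside $\cS$. All open edges at such a vertex lie in its cell. Hence functions that are constant on cells are admissible, and multiplication by them preserves admissibility. Every cell meets $\cS$, so every function on $\cS$ has a unique admissible extension, which obeys the maximum principle in each cell.

For $\mu\in[0,1]$ and $A\subseteq\Z^d$, set
\[
\cE_\mu(h,z;A):=\sum_{x\in A\cap\cC}\Big(\mu\1_\cS(x)h(x)z(x)+\frac12\sum_{y\sim x}\a(xy)(h(y)-h(x))(z(y)-z(x))\Big).
\]
We write $\cE_\mu(h;A)$ if $z=h$, and omit $A$ if $A=\Z^d$. For admissible $h$ and $n\ge K(x)$,
\begin{equation}\label{e.local}
\Big(\osc_{B_n(x)}h\Big)^2+\mu\max_{B_n(x)}h^2\le Cn^d\,\cE_\mu(h;B_{8n}(x)).
\end{equation}
Indeed, by (i), (ii) and the maximum principle, the values of $h$ on $B_n(x)$ lie between its extreme values on $\cS\cap B_{4n}(x)$, and (iii) provides a regular path joining the two extremal points. By (i), $\sum_xK(x)^{-d}\1_{|x-y|\le8K(x)}\le C$ for every $y$. Summing \eqref{e.local} therefore gives
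\begin{equation}\label{e.summed}
\sum_{A}K^{-2d}\big(|\nabla h|^2+\mu h^2\big)\le C\cE_\mu(h;A^+),\qquad A^+:=\bigcup_{x\in A}B_{8K(x)}(x).
\end{equation}
Let $\cH_\mu$ be the Hilbert space of admissible functions with $\cE_\mu(h)<\infty$, taken modulo constants if $\mu=0$.

Let $\rho(x)\in\R^d$ be the barycenter of the cell of $x\in\cC$. Open edges between distinct cells are regular, so
\[
|\rho(x)-x|\le K(x),\qquad\cE_0(\rho_j;\{x\})\le CK(x)^2.
\]
We use $\xi\cdot\rho$ in place of $\xi\cdot x$, whose mean energy may be infinite. An admissible function $\psi$ \emph{solves}
\begin{equation}\label{e.eq}
\cE_\mu(\psi,z)=-\cE_0(\xi\cdot\rho,z)
\end{equation}
\emph{in $A$} if this identity holds for every admissible $z$ whose support in $\cC$ is a finite subset of $A$. For $\mu=0$ and $A=\Z^d$, this means that $\psi+\xi\cdot\rho$ is harmonic.

\begin{lem}\label{l.energy}
There is $\theta\in(0,1)$ such that the following holds, with constants independent of $\mu\in[0,1]$.

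\noindent(1) If $R\ge R_*$ and $\psi$ solves \eqref{e.eq} in $B_{5R}$, then for every $c\in\R$,
\begin{equation}\label{e.cacc}
\cE_\mu(\psi;B_R)\le C(|\xi|^2+\mu c^2)R^d+\frac C{R^2}\sum_{B_{5R}\setminus B_{2R}}K^2(\psi-c)^2.
\end{equation}

\noindent(2) If $R_*\le r\le R$ and $\psi$ solves \eqref{e.eq} in $B_R$, then
\begin{equation}\label{e.hole}
\cE_\mu(\psi;B_r)\le C(r/R)^\theta\big(\cE_\mu(\psi;B_R)+|\xi|^2R^d\big).
\end{equation}
In particular, harmonic functions of finite energy on $\cC$ are constant.

\noindent(3) If $\mu>0$, $\psi$ solves \eqref{e.eq} in $\Z^d$ and $\cE_\mu(\psi;B_R)$ grows at most polynomially, then $\cE_\mu(\psi;B_R)\le C|\xi|^2R^d$ for all $R\ge R_*\vee C\mu^{-1}$.
\end{lem}

\begin{proof}
Let $\chi_0:\R^d\to[0,1]$ be Lipschitz, equal to $1$ for $|x|\le3$ and to $0$ for $|x|\ge4$. Put $\chi=\chi_0(\rho/R)$ and $w=\psi-c$. Then $\a|\nabla\chi|^2\le CK^2R^{-2}$, and $\nabla\chi$ is supported in $B_{5R}\setminus B_{2R}$. On each edge,
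\[
\nabla w\,\nabla(\chi^2w)=|\nabla(\chi w)|^2-w(\ue)w(\bar e)|\nabla\chi|^2,\qquad
|\nabla(\chi^2w)|\le|\nabla(\chi w)|+|w(\ue)\nabla\chi|.
\]
Also $2\psi w\ge\psi^2-c^2$. Testing \eqref{e.eq} with the admissible function $\chi^2w$ gives (1).

Let $s=2+\frac1d$ and let $s'$ be its conjugate exponent, so that $\frac1{s'}-\frac1s=\frac1{2d+1}<\frac1d$. For $R\ge R_*$ and $A\subseteq B_{6R}$, H\"older's inequality, (iv) and \eqref{e.summed} give, for any function $h$,
\begin{equation}\label{e.holder}
\begin{gathered}
R^{-d}\sum_AK^2h^2\le C\Big(R^{-d}\sum_A|h|^s\Big)^{2/s},\\
\Big(R^{-d}\sum_A\big(|\nabla\psi|+\sqrt\mu|\psi|\big)^{s'}\Big)^{2/s'}\le CR^{-d}\cE_\mu(\psi;A^+).
\end{gathered}
\end{equation}
Take $A=B_{5R}\setminus B_{2R}$, and let $c$ be the mean of $\psi$ on $A$. The Sobolev--Poincar\'e inequality on this lattice annulus turns \eqref{e.cacc} into
\[
\cE_\mu(\psi;B_R)\le C|\xi|^2R^d+C\cE_\mu(\psi;B_{6R}\setminus B_R).
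\]
Adding $C\cE_\mu(\psi;B_R)$ to both sides, we get $\cE_\mu(\psi;B_R)\le6^{-\theta}\cE_\mu(\psi;B_{6R})+|\xi|^2R^d$ for some $\theta\in(0,1)$. Iteration proves (2).

For (3), take $c=0$ in \eqref{e.cacc}. By (iv), $K^{2d+2}\le CR$ on $B_{6R}$, so \eqref{e.summed} yields
\[
\cE_\mu(\psi;B_R)\le C|\xi|^2R^d+C(\mu R)^{-1}\cE_\mu(\psi;B_{6R}).
\]
We iterate this inequality. The products $\prod_{j<k}C(\mu6^jR)^{-1}$ decay faster than any exponential in $k$, so the remainder tends to zero.
\end{proof}

By linearity, we assume from now on that $|\xi|\le1$. For $\mu>0$, let $\psi_\mu$ minimize
\[
I_\mu(\psi):=\E\big[\mu\1_\cS(0)\psi(0)^2+\cE_0(\psi+\xi\cdot\rho;\{0\})\big]
\]
over the Hilbert space of shift-covariant admissible fields with $\E[\cE_1(\psi;\{0\})]<\infty$. By stationarity, the Euler--Lagrange equation says that $\psi_\mu$ solves \eqref{e.eq} in $\Z^d$ almost surely. Its energy in $B_R$ is $O(R^d)$ by the ergodic theorem. Lemma~\ref{l.energy}(3) thus shows that, for each $\mu>0$,
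\[
N_p:=1+\|\cE_\mu(\psi_\mu;\{0\})\|_p<\infty\qquad\text{for all }p<\infty.
\]
The minimizer is unique, so the symmetry $x\mapsto-x$ gives $\E[\psi_\mu(0)]=0$.

As $\mu\to0$, $\min I_\mu$ decreases to $\inf I_0$. Hence $\mu\E[\1_\cS(0)\psi_\mu(0)^2]\to0$, and $\psi_\mu$ is a minimizing sequence for $I_0$. By the parallelogram law, it is Cauchy for the seminorm $\E[\cE_0(\cdot\,;\{0\})]^{1/2}$. By \eqref{e.local}, its increments converge in probability to those of a function $\psi_0$, which solves \eqref{e.eq} with $\mu=0$. We define $N_p$ for $\mu=0$ in the same way.

\subsection{Resampling one conductance}
Fix $\mu\in[0,1]$, and write $\psi=\psi_\mu$. On $\cC$, set $\ell_\xi=\psi+\xi\cdot\rho$ and $\phi=\ell_\xi-\xi\cdot x$; we will see that $\phi$ is the corrector when $\mu=0$. Define the flux
\[
J_j(x):=\cE_0(\ell_\xi,\rho_j;\{x\}),\qquad x\in\Z^d.
\]
Each of the fields $Z\in\{\psi,\phi,J_j\}$ has the form $Z(x)=L_x\psi+Z_0(x)$. Here $L_xh$ is $h(x)$ or $\cE_0(h,\rho_j;\{x\})$, the term $Z_0$ does not involve $\psi$, and $|Z_0|\le CK^2$.

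For an edge $e$, let $n=n_e:=K(\ue)\vee K'(\ue)$, and set
\[
B^e:=B_{100n}(\ue),\qquad Y_e:=Cn^C\big(1+\cE'_\mu(\psi';B^e)\big),\qquad Y(x):=\sum_eY_e\1_{x\in B^e},
\]
with $C$ large. Decomposing according to the integer part of $n$, which has all moments, and using H\"older's inequality, we get
\begin{equation}\label{e.Y}
\|Y(x)\|_q\le C_{p,q}N_p\qquad(1\le q<p).
\end{equation}

\begin{lem}\label{l.resample}
There is a linear form $T_e$ on admissible functions, with
\begin{equation}\label{e.T}
T_e(z)^2\le Y_e\,\cE_\mu(z;B^e),
\end{equation}
which has the following property. Let $F=\sum_xg(x)Z(x)$, where $Z\in\{\psi,\phi,J_j\}$ and $g$ is deterministic and finitely supported. Suppose that $v\in\cH_\mu$ satisfies $\cE_\mu(v,z)=\sum_xg(x)L_xz$ for all admissible $z$ of finite energy. Then
\begin{equation}\label{e.resample}
\big(F-F^e-T_e(v)\big)^2\le Y_e\sum_{B^e}g^2.
\end{equation}
Moreover, $\psi-\psi'$ has finite energy outside a finite set.
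\end{lem}

\begin{proof}
In this proof, boxes are centered at $\ue$. The graphs $\cC$ and $\cC'$ differ at most by $e$ and a finite cluster attached to it, and the same is true of $\cS$ and $\cS'$. So they agree outside $B_{2n}$. A cell of either environment that is not contained in $B_{4n}$ avoids $B_{2n}$, and is therefore a cell of both. Let $D$ be the union of $B_{4n}$ and the cells that meet it. This set is the same in both environments, it is contained in $B_{6n-1}$, and the edges of $\cC$ leaving it are regular. Moreover, $\rho=\rho'$ outside $D$.

If $h$ is admissible in one environment, let $\hat h$ be equal to $h(\ue)$ on $D$ and to $h$ elsewhere. Then $\hat h$ is admissible in both. By \eqref{e.local}, its energy in $B_{20n}$, in either environment, is at most $Cn^{2d}$ times that of $h$ in $B^e$. Define
\begin{equation}\label{e.defT}
\begin{split}
T_e(z):={}&\cE'_\mu(\psi',\hat z;B_{6n})+\cE'_0(\xi\cdot\rho',\hat z;B_{6n})\\
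&-\cE_\mu(\hat\psi',z;B_{6n})-\cE_0(\xi\cdot\rho,z;B_{6n}).
\end{split}
\end{equation}
The Cauchy--Schwarz inequality gives \eqref{e.T}.

Let $z$ be admissible and finitely supported. Test the equation for $\psi$ with $z$ and the equation for $\psi'$ with $\hat z$. Since the contributions of the sites outside $B_{6n}$ cancel, we find
\begin{equation}\label{e.diff}
\cE_\mu(\psi-\hat\psi',z)=T_e(z).
\end{equation}
Let $w\in\cH_\mu$ represent $T_e$, so that $\cE_\mu(w)\le Y_e$. Then $\psi-\hat\psi'-w$ solves \eqref{e.eq} with $\xi=0$. If $\mu>0$, it vanishes by Lemma~\ref{l.energy}(3). Letting $\mu\to0$ and using Fatou's lemma, we see that $\psi-\hat\psi'$ has finite energy for $\mu=0$ too, and Lemma~\ref{l.energy}(2) then identifies it with $w$. In all cases, \eqref{e.diff} holds for every $z\in\cH_\mu$. Taking $z=v$ gives
\[
F-F^e-T_e(v)=\sum_xg(x)\big(L_x\hat\psi'+Z_0(x)-L_x'\psi'-Z_0'(x)\big).
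\]
The bracket vanishes outside $B_{10n}$, by (i) and (ii). Inside, its square is at most $Cn^C(1+\cE_\mu'(\psi';B^e))$, by \eqref{e.local} and the energy bound on $\hat\psi'$. This proves \eqref{e.resample}.
\end{proof}

For $R\ge1$, put $\bar R:=R\vee R_*$.

\begin{lem}\label{l.sens}
Let $8d/\theta\le q<p$ and $R\ge1$. The constants below do not depend on $\mu$ or $R$.

\noindent(1) There is a random variable $\mathcal Y_R$ with $\|\mathcal Y_R\|_q\le C_{p,q}R^{d/q}N_p$ such that the following holds. If $v\in\cH_\mu$ satisfies $|\cE_\mu(v,z)|\le A\,\cE_\mu(z;B_{6\bar R})^{1/2}$ for all $z\in\cH_\mu$, then $\sum_eT_e(v)^2\le A^2\mathcal Y_R$.

\noindent(2) If $g$ is deterministic and supported in $B_R$, and $Z\in\{\nabla_j\psi,\sqrt\mu\,\psi,\nabla_j\phi,J_j\}$, then
\begin{equation}\label{e.sens}
\Big\|\sum_xg(x)\big(Z(x)-\E[Z(x)]\big)\Big\|_{2q}^2\le C_{p,q}R^{2d/q}N_p\sum_xg(x)^2.
\end{equation}
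\end{lem}

\begin{proof}
Taking $z=v$ gives $\cE_\mu(v)\le A^2$. For $t\ge6\bar R$, let $z\in\cH_\mu$ represent the form $\cE_\mu(v,\cdot\,;B_{t+1}^c)$. Then $\cE_\mu(z)\le\cE_\mu(v;B_{t+1}^c)$, and $z$ solves \eqref{e.eq} in $B_t$ with $\xi=0$. By \eqref{e.hole},
\[
\cE_\mu(v;B_{t+1}^c)=\cE_\mu(v,z)\le CA(\bar R/t)^{\theta/2}\cE_\mu(v;B_{t+1}^c)^{1/2}.
\]
Summing over dyadic scales, we get $\sum_x(1+|x|/\bar R)^{\theta/2}\cE_\mu(v;\{x\})\le CA^2$. By \eqref{e.T}, $\sum_eT_e(v)^2\le\sum_xY(x)\cE_\mu(v;\{x\})$. We may therefore take
\[
\mathcal Y_R:=CR_*^{\theta/2}\sup_x\,(1+|x|/R)^{-\theta/2}\,Y(x).
\]
To estimate its norm, bound the supremum by the $\ell^{q_1}$ norm for some $q_1\in(q,p)$, and use \eqref{e.Y} and H\"older's inequality.

For (2), we use the moment form of the Efron--Stein inequality \cite{BBLM}:
\begin{equation}\label{e.ES}
\|F-\E[F]\|_{2q}^2\le C_q\Big\|\sum_e(F-F^e)^2\Big\|_q.
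\end{equation}
It extends to countably many variables by martingale convergence. Lemma~\ref{l.resample} applies to $F=\sum gZ$, after a summation by parts if $Z$ is a gradient. By \eqref{e.summed} and the bound on the energy of $\rho$, the corresponding $v$ satisfies the assumption of (1) with $A^2=C\max_{B_R}K^{2d}\sum g^2$. Thus
\[
\sum_e(F-F^e)^2\le2A^2\mathcal Y_R+2\sum_xY(x)g(x)^2.
\]
Every moment of $\max_{B_R}K$ grows more slowly than any positive power of $R$, so H\"older's inequality gives \eqref{e.sens}.
\end{proof}

\subsection{Moment bounds}

\begin{lem}\label{l.moments}
For every $p<\infty$, $N_p$ is bounded uniformly in $\mu\in[0,1]$.
\end{lem}

\begin{proof}
By Fatou's lemma, we may assume that $\mu>0$, so that $N_p$ is finite. We may also take $p$ large, and choose $q\ge8d/\theta$ with $q<p<q(1+\frac\theta{4d})$.

\smallskip\noindent\emph{Step 1.} We show that for some $C_0$ and all large integers $R$,
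\begin{equation}\label{e.excess}
X_R:=\big(\cE_\mu(\psi;B_R)-C_0R^d\big)_+\quad\text{satisfies}\quad\|X_R\|_q\le CR^{2d/q}N_p.
\end{equation}
Let $\sigma\in(0,\frac12)$ and $r=\lfloor\sigma R\rfloor$, and let $\bar\psi(x)$ be the mean of $\psi$ on $B_r(x)$. We have
\[
|\psi-\bar\psi|(x)\le C\sum_{y\in B_r(x)}(1+|x-y|)^{1-d}|\nabla\psi(y)|.
\]
By Young's inequality, and since $1-\frac d{2d+1}>\frac12$,
\[
\Big(R^{-d}\sum_{B_{5R}}|\psi-\bar\psi|^s\Big)^{1/s}\le C\sigma^{1/2}R\,\Big(R^{-d}\sum_{B_{5R+r}}|\nabla\psi|^{s'}\Big)^{1/s'}.
\]
In \eqref{e.cacc}, let $c$ be the mean of $\bar\psi$ on $B_{5R}$. Use \eqref{e.holder}, and apply the Sobolev--Poincar\'e inequality to $\bar\psi-c$. On the event $\{R\ge R_*\}$, we obtain
\[
\cE_\mu(\psi;B_R)\le C_1R^d+C_1\sigma\,\cE_\mu(\psi;B_{6R})+C_1\sum_{B_{5R}}\big(|\nabla\bar\psi|^2+\mu\bar\psi^2\big),
\]
with $C_1\ge1$ independent of $\sigma$. Choose $\sigma$ with $6^dC_1\sigma=\frac12$, let $C_0=2C_1$, and cover $B_{6R}$ by $6^d$ translates of $B_R$. By stationarity,
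\[
\|X_R\|_q\le\tfrac12\|X_R\|_q+CR^d\big\||\nabla\bar\psi(0)|^2+\mu\bar\psi(0)^2\big\|_q+\big\|\1_{R<R_*}\cE_\mu(\psi;B_R)\big\|_q.
\]
Since $\psi$ is centered, \eqref{e.sens} bounds the second term by $CR^{2d/q}N_p$. The third is at most $CR^dN_p\,\P[R_*>R]^{1/q-1/p}\le CN_p$. This proves \eqref{e.excess}.

\smallskip\noindent\emph{Step 2.} Let $t$ be large and $R=\lfloor t^{1/d}\rfloor$. If $R_*\le R^{1/2}$, then \eqref{e.hole} gives
\[
\cE_\mu(\psi;\{0\})\le CR^{-\theta/2}(X_R+R^d)\le CR^{-\theta/2}X_R+t/2.
\]
Since $2d/q\le\theta/4$, Markov's inequality and \eqref{e.excess} yield
\[
\P\big[\cE_\mu(\psi;\{0\})>t\big]\le Ct^{-2p}+CN_p^q\,t^{-q(1+\frac\theta{4d})}.
\]
Integrating against $t^{p-1}\,dt$, we get $N_p^p\le C+CN_p^q$. As $q<p$, this bounds $N_p$.
\end{proof}

From now on, $\mu=0$. For random variables depending on $R\ge1$, we write $X\prec R^t$ if $\|X\|_p\le C_{p,\delta}R^{t+\delta}$ for all $p<\infty$ and $\delta>0$. This relation is compatible with products and with maxima of polynomially many terms. We have $\bar R\prec R$ and $\mathcal Y_R\prec1$. The maximum over $B_{6\bar R}$ of a stationary field with all moments is also $\prec1$.

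\begin{proof}[Proof of Theorem~\ref{t.limit}(1)]
By \eqref{e.local} and Lemma~\ref{l.moments}, $\nabla\phi$ has all moments. It is centered, being the limit in $L^1$ of gradients of stationary fields. The effective resistance between $0$ and $x$ in the lattice box $B_{|x|}$ is $O(\log(2+|x|))$. So $\phi(x)-\phi(0)=\sum g\cdot\nabla\phi$ for a unit flow $g$ in this box with $\sum|g|^2\le C\log(2+|x|)$. By \eqref{e.sens},
\begin{equation}\label{e.growth}
\max_{B_{6\bar R}}|\phi-\phi(0)|\prec1.
\end{equation}
By the Borel--Cantelli lemma, $\phi$ is sublinear, and hence is a corrector. The difference $h$ of two correctors satisfies $\cE_0(h;B_R)=o(R^d)$ by \eqref{e.cacc}, so it is constant by the ergodic theorem.

By Poincar\'e's inequality, a function of zero sum on $B_{R+1}$ is the divergence of a field on this box whose $\ell^2$ norm is at most $CR$ times larger. Hence, by \eqref{e.sens},
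\begin{equation}\label{e.avg}
\int f(x)\phi(Rx)\,dx\prec R^{1-d/2},
\end{equation}
uniformly over $f$ supported in $[-1,1]^d$ with $|f|\le1$ and $\int f=0$. If $d\ge3$, it follows that the means of $\phi-\phi(0)$ over cubes of side $2^k$ converge in every $L^p$, to a limit that does not depend on the center of the cubes. Subtracting this limit gives the stationary centered corrector. For it, \eqref{e.avg} holds without the condition $\int f=0$.
\end{proof}

Test the Euler--Lagrange equation of $I_\mu$ with the minimizer for the direction $e_j$, and let $\mu\to0$. Together with the lattice symmetries, this gives
\begin{equation}\label{e.flux}
\E[J_j(0)]=\E[\cE_0(\ell_\xi,\ell_{e_j};\{0\})]=\ah\,\xi_j.
\end{equation}
The constant $\ah$ is finite. It is positive because $\ell_{e_1}$ is not constant, by sublinearity of the corrector.

\subsection{Proof of the scaling limit}
We first compute the effect of one edge on the harmonic coordinates. If both endpoints of $e$ are in $\cC$, let $G_e$ minimize $\frac12\cE_0(z)-\nabla z(e)$ among all functions of finite energy on $\cC$. Then $\cE_0(G_e,z)=\nabla z(e)$ for all such $z$, so $G_e$ is harmonic away from the endpoints of $e$. The number $\mathsf r:=\nabla G_e(e)=\cE_0(G_e)$ is positive, and $\a(e)\mathsf r\le1$ because $\cE_0(G_e)\ge\a(e)\mathsf r^2$. Truncation shows that $G_e(\ue)\le G_e\le G_e(\bar e)$.

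\begin{lem}\label{l.edge}
(1) If $\cC$ and $\cC'$ have the same vertices, among which are both endpoints of $e$, then up to an additive constant,
\begin{equation}\label{e.rankone}
\ell'=\ell+(\a(e)-\a'(e))\,u'(e)\,G_e.
\end{equation}
In all cases, $u'(e)$ is a positive multiple of $u(e)$. In particular, $H_e$ is symmetric and semi-definite, with the sign of $\a(e)-\a'(e)$.

\noindent(2) We have $T_e(\ell_\eta)=-\eta\cdot H_e\xi$ for all $\eta\in\R^d$, and $H_e$ has all moments.

\noindent(3) We have $H_e=h_e-h_e'$, where $h_e:=\E[H_e\,|\,\a]$, and $h_e$ has mean zero given $(\a(b))_{b\ne e}$.
\end{lem}

\begin{proof}
If the vertex sets of $\cC$ and $\cC'$ differ, then the larger cluster is obtained from the smaller one by attaching a finite graph through $e$. Harmonic functions are constant on the part attached, including $e$, so $u(e)=u'(e)=0$. Both also vanish if the vertex sets agree and miss an endpoint of $e$. In the remaining case, the difference of the two sides of \eqref{e.rankone} is harmonic. It has finite energy by Lemma~\ref{l.resample}, so it is constant. Evaluating \eqref{e.rankone} across $e$ gives
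\begin{equation}\label{e.uu}
u(e)=\big(1+(\a'(e)-\a(e))\mathsf r\big)u'(e).
\end{equation}
The factor is non-negative. Exchanging the environments shows that $u(e)$ and $u'(e)$ vanish together, which proves (1).

For $z=\ell_\eta$, formula \eqref{e.defT} reads $T_e(z)=\cE_0'(\ell'_\xi,\hat z;B_{6n}(\ue))-\cE_0(h,z;B_{6n}(\ue))$, with $h=\ell'_\xi$ outside $D$. Since $\ell_\xi'$ and $z$ are harmonic in their respective environments, the values of $\hat z$ and $h$ on $D$ do not matter. Replace these functions by $z$ and $\ell'_\xi$. Only the edge $e$ can then contribute, and it gives $-\eta\cdot H_e\xi$. The moment bounds follow from \eqref{e.T}.

For (3), freeze the other conductances. Let $u^s$ be the value of $u(e)$ when $\a(e)=s$, and let $H(s,t)=(s-t)u^s\otimes u^t$. For almost every triple $(s,t,w)$ of independent conductances, either $u^s=u^t=u^w=0$, or \eqref{e.uu} gives
\[
H(s,t)=\Big(\frac{s-w}{1+(s-w)\mathsf r}-\frac{t-w}{1+(t-w)\mathsf r}\Big)u^w\otimes u^w,
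\]
with $\mathsf r$ computed for $\a(e)=w$. In both cases, $H(s,t)=H(s,w)-H(t,w)$. Averaging over $w$ gives $H_e=h_e-h'_e$, and $h_e$ is conditionally centered because $H(s,t)=-H(t,s)$.
\end{proof}

Let $\bar v\in C^3(\R^d)$ be supported in $[-1,1]^d$, with $\|\bar v\|_{C^3}\le1$. Let $f=-\ah\Delta\bar v$ and $R=1/\eps\ge1$. Then
\[
\Phi_\xi^\eps(f)=R^{-d/2}F,\qquad F:=\sum_xf_R(x)\phi_\xi(x),\qquad f_R(x):=\frac1R\int_{x+[-\frac12,\frac12]^d}f(y/R)\,dy.
\]
Since $\sum f_R=0$, we have $\E[F]=0$.

\begin{lem}\label{l.twoscale}
Let $p_e:=\nabla\bar v(\ue/R)$ and $\delta_e:=F-F^e+p_e\cdot H_e\xi$. Then $\sum_e\delta_e^2\prec R^{d-1}$, uniformly in $\bar v$.
\end{lem}

\begin{proof}
Let $v\in\cH_0$ represent $z\mapsto\sum f_Rz$. In this proof, we normalize the correctors to vanish at the origin. We compare $v$ with
\[
V:=R\,\bar v(\rho/R)+P\cdot(\ell-\rho),\qquad P:=(\nabla\bar v)(\rho/R).
\]
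The function $V$ is admissible and supported in $B_{2\bar R}$. By Lemma~\ref{l.edge}(2),
\[
\delta_e=\big(F-F^e-T_e(v)\big)+T_e(V-p_e\cdot\ell)+T_e(v-V).
\]
By \eqref{e.resample}, the squares of the first terms sum to at most $\sum Yf_R^2\prec R^{d-2}$. We treat the other two terms in turn.

\smallskip\noindent\emph{Step 1.} Write $h_b$ for the mean of a function $h$ over the endpoints of an edge $b$, so that $\nabla(hz)=h_b\nabla z+z_b\nabla h$. Taylor's formula and \eqref{e.growth} give, on the edges of $\cC$,
\begin{equation}\label{e.gradV}
\nabla V(b)=P_b\cdot\nabla\ell(b)+\zeta(b),\qquad\max|\zeta|\prec R^{-1}.
\end{equation}
The error $\zeta$ vanishes on edges inside a cell, so it is supported on regular edges of $B_{3\bar R}$. For $b$ touching $B^e$, we have $|P_b-p_e|\le Cn_e/R$. By \eqref{e.T}, it follows that $T_e(V-p_e\cdot\ell)\prec R^{-1}$, uniformly in $e$. If $|\ue|>4R$, this quantity vanishes unless $n_e\ge c|\ue|$, an event whose probability decays faster than any power of $|\ue|$. Therefore $\sum_eT_e(V-p_e\cdot\ell)^2\prec R^{d-2}$.

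\smallskip\noindent\emph{Step 2.} By Lemma~\ref{l.sens}(1), it remains to show that
\begin{equation}\label{e.goal}
\sup\big\{|\cE_0(v-V,z)|\ :\ z\in\cH_0,\ \cE_0(z;B_{6\bar R})\le1\big\}\prec R^{(d-1)/2}.
\end{equation}
All the estimates below hold for the supremum over such $z$. We choose $z$ with mean zero on $B_{3\bar R}$. By \eqref{e.summed} and Poincar\'e's inequality,
\[
\|\nabla z\|_{\ell^2(B_{3\bar R})}\prec1,\qquad\|z\|_{\ell^2(B_{3\bar R})}\prec R.
\]
The contribution of $\zeta$ to $\cE_0(V,z)$ is $\prec R^{d/2-1}$. Since $\ell$ is harmonic and $Pz$ has finite support, the contribution of the first term in \eqref{e.gradV} is
\[
-\sum_b\a(b)\,z_b\,\nabla\ell(b)\cdot\nabla P(b)=-\sum_xz(x)\sum_{i=1}^d\cE_0(\ell_{e_i},P_i;\{x\}).
\]
For an edge $xy$ of $\cC$,
\[
P(y)-P(x)=R^{-1}\nabla^2\bar v(x/R)(\rho(y)-\rho(x))+O\big(R^{-2}K(x)|\rho(y)-\rho(x)|\big),
\]
and the error is again supported on regular edges. Also, $f_R(x)=-R^{-1}\ah\Delta\bar v(x/R)+O(R^{-2})$. Up to an error $\prec R^{d/2-1}$, we conclude that $\cE_0(v-V,z)$ equals
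\[
\frac1R\sum_xz(x)m(x),\qquad m(x):=\sum_{i,j}\big(\cE_0(\ell_{e_i},\rho_j;\{x\})-\ah\1_{i=j}\big)\,\partial_i\partial_j\bar v(x/R).
\]
Cover $B_R$ by disjoint cubes $\square$ of side $r=\lfloor R^{1/2}\rfloor$, and let $z_\square$ be the mean of $z$ on $\square$. We have $\max|m|\prec1$, and $\sum_{x\in\square}m(x)\prec r^{d/2}$ by \eqref{e.flux} and \eqref{e.sens}. Splitting $z=(z-z_\square)+z_\square$ and using Poincar\'e's inequality in each cube, we get
\begin{align*}
\frac1R\Big|\sum_xz(x)m(x)\Big|
&\le\frac{Cr}R\|\nabla z\|_{\ell^2(B_{3\bar R})}\|m\|_{\ell^2}+\frac1R\|z\|_{\ell^2(B_{3\bar R})}\Big(\sum_\square r^{-d}\Big|\sum_{x\in\square}m(x)\Big|^2\Big)^{1/2}\\
&\prec R^{(d-1)/2}+R^{d/4}.
\end{align*}
Since $d\ge2$, this proves \eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.limit}(2)]
The statements on \eqref{e.Q} follow from \eqref{e.flux}, the lines after it, and Lemma~\ref{l.edge}(2). We prove the convergence in three steps.

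\smallskip\noindent\emph{Step 1.} Let $f=-\ah\Delta\bar v$ be as above. By \eqref{e.ES} and Lemma~\ref{l.twoscale},
\begin{equation}\label{e.unif}
\sup_{\eps\le1}\|\Phi_\xi^\eps(f)\|_p\le C_p\qquad(p<\infty).
\end{equation}
Condition on the labels, and consider the Hoeffding decomposition $F=\sum_AF_A$, indexed by finite sets of edges. The variable $\E_e[F-F^e]$ is the sum of the $F_A$ for which $e$ has the largest label in $A$. Hence
\[
F=\sum_e\E_e[F-F^e]=-\sum_ep_e\cdot M_e\xi+\sum_e\E_e[\delta_e].
\]
By Lemma~\ref{l.edge}(3), the terms of each sum are martingale differences for the order given by the labels. The last sum thus has second moment at most $\sum_e\E[\delta_e^2]=o(R^d)$.

Put $X_e=R^{-d/2}p_e\cdot M_e\xi$. The field $(M_e)$ has all moments, and it is a shift-covariant function of i.i.d.\ variables. Therefore $\max_e|X_e|\to0$ in $L^2$, and the ergodic theorem gives
\[
\sum_eX_e^2\longrightarrow\int\nabla\bar v\cdot\Qh_\xi\nabla\bar v\qquad\text{in probability}.
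\]
These two conditions imply the martingale central limit theorem \cite{McL}, so $\Phi_\xi^\eps(f)$ converges in law to $\Phi_\xi(f)$. By scaling, this holds for every compactly supported $\bar v\in C^3$.

\smallskip\noindent\emph{Step 2.} Let $f\in C^3_c(\R^d)$, with $\int f=0$ if $d=2$, and let $\bar v=(-\ah\Delta)^{-1}f$. With $\omega=\max(d-2,1)$, we have $|\nabla^j\bar v(x)|\le C(1+|x|)^{-\omega-j}$ for $j\le3$. A dyadic partition of unity gives $\bar v=\sum_{k\ge0}2^{-k\omega}\bar v_k(2^{-k}\cdot)$, with $\bar v_k$ bounded in $C^3$ and supported in $[-1,1]^d$. We claim that
\[
\Phi^\eps_\xi(f)=\sum_{k\ge0}2^{-k(\omega+1-d/2)}\,\Phi_\xi^{2^{-k}\eps}(-\ah\Delta\bar v_k).
\]
Note that $\omega+1-d/2>0$. For large $n$, the remainder after the term $k=n$ corresponds to a test function $2^{-n(\omega+2)}g_n(2^{-n}\cdot)$, where the $g_n$ are uniformly bounded, supported in $[-1,1]^d$, and of integral zero if $d=2$. By \eqref{e.avg}, it tends to zero for fixed $\eps$, which proves the claim. By \eqref{e.unif}, the series converges in $L^p$ uniformly in $\eps\le1$. The series for $\nabla\bar v$ converges in $L^2(\R^d)$. So the convergence in law and the bound \eqref{e.unif} extend to $f$, with a constant that depends only on $p$, $\|f\|_{C^3}$ and the radius of the support.

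\smallskip\noindent\emph{Step 3.} By stationarity, \eqref{e.unif} is uniform over the translates of $f$. It also holds for $\eps\ge1$, by part (1). Rescaling gives
\[
\sup_{\eps\le1}\ \sup_{x\in\R^d}\ 2^{dn}\big\|\Phi^\eps_\xi\big(f(2^n(\cdot-x))\big)\big\|_p\le C_{p,f}\,2^{n(d/2-1)}\qquad(n\ge0).
\]
By \cite[Theorem~1.1]{FM}, if such a bound holds with right-hand side $C2^{-nt}$ for a certain finite family of compactly supported functions, which can be taken of class $C^4$, then the fields are tight in $C^\kappa_{\rm loc}$ for $\kappa<t-d/p$. We apply this, with $p$ large, to $\nabla\Phi^\eps_\xi$ with $t=-d/2$, and for $d\ge3$ to $\Phi^\eps_\xi$ with $t=1-d/2$. Step 2 identifies the limit.
\end{proof}

\section{Non-Markov property}\label{s.markov}

We now show that the field obtained in Theorem~\ref{t.limit} is never a classical GFF, that is, a Gaussian field whose covariance is the Green function of $-\nabla\cdot\mathbf b\nabla$ for a positive definite matrix $\mathbf b$.

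For a closed set $A$, let $\mathcal F(A)$ be the intersection, over all open $O\supseteq A$, of the completed $\sigma$-algebras generated by $\{\Phi_\xi(f):f\in C_c^\infty(O)\}$. As in \cite{GM}, the Markov property with respect to an open set $U$ is the conditional independence of $\mathcal F(\overline U)$ and $\mathcal F(U^c)$ given $\mathcal F(\partial U)$. It holds trivially if $U$ is empty or dense.

\begin{thm}\label{t.never}
Let $d\ge2$. Assume \eqref{e.hyp}, and that $\a(e)$ is not deterministic. There exist $\alpha>\beta>\gamma>0$ such that for all $\xi\in\R^d$ and $i\neq j$,
\begin{equation}\label{e.abc}
[\Qh_\xi]_{ii}=\alpha\,\xi_i^2+\gamma\sum_{k\ne i}\xi_k^2,\qquad[\Qh_\xi]_{ij}=(\beta+\gamma)\,\xi_i\xi_j.
\end{equation}
For every $\xi\ne0$, the matrix $\Qh_\xi$ is positive definite and is not a multiple of the identity, and $\Phi_\xi$ is not a classical GFF. If $d\ge3$, then $\Phi_\xi$ is not Markovian with respect to any open set that is neither empty nor dense.
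\end{thm}

The law of the limit determines $\Qh_\xi$, so our tensor agrees with that of \cite{GM} in their setting. Their expansion says that, at small contrast $\tau$, $\alpha$ is of order $\tau^2$ and $\beta+\gamma$ is of order $\tau^4$. For uniformly elliptic laws, the non-degeneracy of the fluctuation tensor appears in \cite[Theorem~1]{DGO}.

For the strict inequalities, we need to know that two harmonic coordinates cannot vary on disjoint sets of edges.

\begin{lem}\label{l.overlap}
Under the assumptions of Theorem~\ref{t.never}, for all $\xi,\eta\ne0$, there is $k$ such that
\[
\P\big[(\xi\cdot u(e_k))\,(\eta\cdot u(e_k))\ne0\big]>0.
\]
\end{lem}

\begin{proof}
Suppose not. Then, almost surely, there is no edge of $\cC$ across which both $\ell_\xi$ and $\ell_\eta$ vary. Call $x\in\cC$ \emph{$\xi$-active} if $\ell_\xi$ varies across some open edge at $x$. By harmonicity, such a site starts an infinite open path along which $\ell_\xi$ strictly increases, and another along which it strictly decreases. Active sites of both kinds exist, since the correctors are sublinear.

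Let $m\ge0$ be the least integer such that, with positive probability, a $\xi$-active site $x$ and an $\eta$-active site $x_1$ are at graph distance $m$ in $\cC$. We can fix $x$, $x_1$ and two neighbors $y,z$ of $x$ such that, with positive probability, the following also hold:
\begin{itemize}
\item the edges $e=xy$ and $xz$ are open, and $\ell_\xi(y)\ne\ell_\xi(x)$;
\item if $m=0$, then $\ell_\eta(z)\ne\ell_\eta(x)$;
\item if $m\ge1$, then $z$ lies on a shortest open path from $x$ to $x_1$.
\end{itemize}
We work on this event. We have $\ell_\xi(z)=\ell_\xi(x)$, by our assumption if $m=0$, and by minimality if $m\ge1$.

The monotone paths of $\ell_\xi$ join $y$ to infinity while avoiding $x$, and $x$ to infinity while avoiding $y$. The site $z$ is also joined to infinity while avoiding $x$. If $m=0$, we use a monotone path of $\ell_\eta$ from $z$. If $m\ge1$, we go to $x_1$ and then follow a monotone path of $\ell_\eta$, which misses $x$ because $x$ is not $\eta$-active.

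Almost surely, $\cC\setminus\{x\}$ has only one infinite component. This is clear if all edges are open. Otherwise, it follows from the uniqueness of the infinite cluster after closing the edges at $x$. So an open path joins $z$ to $y$ and avoids $x$. The function $G_e$ is extremal at $x$ and harmonic outside $\{x,y\}$. If $G_e(z)=G_e(x)$, the maximum principle along this path gives $G_e(y)=G_e(x)$, which is false. Hence $G_e(z)\ne G_e(x)$.

Now resample $e$. With positive conditional probability, $\a'(e)\ne\a(e)$. The vertex set of $\cC$ does not change, since both endpoints of $e$ are joined to infinity without using $e$. We have $\eta\cdot u(e)=0$ and $\xi\cdot u(e)\ne0$, so Lemma~\ref{l.edge}(1) gives
\[
\nabla\ell_\eta'=\nabla\ell_\eta,\qquad\ell'_\xi(z)\ne\ell'_\xi(x).
\]
If $m=0$, both $\ell_\xi'$ and $\ell'_\eta$ vary across $xz$. If $m\ge1$, then in the new environment $z$ is $\xi$-active, $x_1$ is $\eta$-active, and their distance is at most $m-1$. Either conclusion is a contradiction, because the new environment has the same law as $\a$.
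\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.never}]
\emph{Step 1.} We represent $\Qh$ as an average over semi-definite matrices, by an interpolation in the spirit of the covariance formula of \cite{Ch}. For $t\in[0,1]$, let $S_e(t)$ be the conditional expectation of $H_e$ given $\a(e)$, $\a'(e)$, the labels of the other edges, and the conductances $\a(b)$ with $b\ne e$ and $U_b<t$. The sign of $H_e$ is determined by $\a(e)$ and $\a'(e)$, so $S_e(t)$ is symmetric and semi-definite. Moreover,
\[
S_e(0)=\E[H_e\,|\,\a(e),\a'(e)],\qquad S_e(1)=H_e.
\]
The map $t\mapsto S_e(t)$ is continuous in $L^2$. This is clear when $H_e$ is replaced by a function of finitely many conductances, and follows in general by approximation.

By Lemma~\ref{l.edge}(3), given $U_e=t$, the matrix $S_e(t)$ is the difference of two copies of $M_e$ that are independent and centered conditionally on the labels and on the conductances with smaller label. Hence
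\[
\eta\cdot\Qh_\xi\eta=\big\langle(\eta\cdot S\xi)^2\big\rangle,\qquad\text{where}\quad
\langle g(S)\rangle:=\frac12\sum_{k=1}^d\int_0^1\E\big[g(S_{e_k}(t))\big]\,dt.
\]
The tensor $\langle S\otimes S\rangle$ is invariant under permutations and reflections of the coordinates. This gives \eqref{e.abc}, with
\[
\alpha=\langle S_{11}^2\rangle,\qquad\beta=\langle S_{11}S_{22}\rangle,\qquad\gamma=\langle S_{12}^2\rangle.
\]

\smallskip\noindent\emph{Step 2.} Let $\xi,\eta\ne0$. By Lemmas~\ref{l.overlap} and~\ref{l.edge}(1), $\E[(\eta\cdot H_{e_k}\xi)^2]>0$ for some $k$. Continuity at $t=1$ gives $\eta\cdot\Qh_\xi\eta>0$, so $\Qh_\xi$ is positive definite. The choice $(\xi,\eta)=(e_1,e_2)$ gives $\gamma>0$, and the choice $(e_1+e_2,e_1-e_2)$ gives $\alpha>\beta$.

Next,
\[
\beta-\gamma=\langle S_{11}S_{22}-S_{12}^2\rangle,
\]
and the integrand is non-negative because $S$ is semi-definite. By Lemma~\ref{l.overlap}, we can choose $e=e_k$ such that $[H_e]_{11}[H_e]_{22}\ne0$ with positive probability. Given $\a(e)$ and $\a'(e)$, these two entries have a fixed common sign. So $[S_e(0)]_{11}[S_e(0)]_{22}>0$ with positive probability. On the other hand, the reflection of the first coordinate about the midpoint of $e$ preserves the lattice and the unoriented edge $e$, and changes the sign of $[H_e]_{12}$. Thus $[S_e(0)]_{12}=0$. Continuity at $t=0$ gives $\beta>\gamma$.

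\smallskip\noindent\emph{Step 3.} Let $\xi\ne0$. If $\xi$ has two non-zero coordinates, then $\Qh_\xi$ has a non-zero off-diagonal entry, since $\beta+\gamma>0$. If it has only one, then $\Qh_\xi$ has two distinct diagonal entries, since $\alpha>\gamma$. So $\Qh_\xi$ is not a multiple of the identity.

If $\Phi_\xi$ were a classical GFF, then \eqref{e.var}, written in Fourier variables, would give the polynomial identity
\[
(k\cdot\Qh_\xi k)\,(k\cdot\mathbf bk)=\ah^2\,(k\cdot k)^2\qquad(k\in\R^d).
\]
For $d\ge2$, the polynomial $k\cdot k$ is irreducible over $\R$. This would force $\Qh_\xi$ to be a multiple of the identity.

Finally, let $d\ge3$. By \cite[Theorem~2.1]{GM}, if $\Qh_\xi$ is positive definite and not a multiple of the identity, then the solution of \eqref{e.Phi} is not Markovian with respect to an open set $U$ such that $U$ and $\R^d\setminus\overline U$ are both non-empty. This gives the last assertion.
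\end{proof}

\appendix

\section{A percolation lemma}\label{a.perco}

We prove Lemma~\ref{l.geom}. Call a site $x$ \emph{good} if:
\begin{enumerate}
\item[(a)] the open subgraph of $B_{3N}(x)$ has exactly one component $S(x)$ of diameter larger than $N$, and this component joins $B_N(x)$ to the boundary of $B_{3N}(x)$;
\item[(b)] every open edge of $B_{3N}(x)$ is regular.
\end{enumerate}
Under \eqref{e.hyp}, property (a) fails with probability at most $Ce^{-cN}$; see \cite{AP} or \cite[Theorem~4.1]{De}. We choose $N$, and then $\lambda$ and $\Lambda$, so that a site is bad with probability at most $\frac12(20N)^{-d}$.

Two sites are $*$-adjacent if they are at distance one. Let $\mathsf d(y)=0$ if $y$ is good. Otherwise, let $\mathsf d(y)$ be one plus the diameter of the bad $*$-cluster of $y$. Along a bad $*$-path starting from $y_0=y$, let $y_{j+1}$ be the site following the last visit to $B_{6N}(y_j)$. The boxes $B_{3N}(y_j)$ are disjoint, and there are at most $(20N)^d$ choices for $y_{j+1}$ given $y_j$. Hence $\P[\mathsf d(y)\ge n]\le Ce^{-cn}$. We set
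\[
K(x):=100N+\sup_y\Big(10\,\mathsf d(y)-\frac{|x-y|}{100}\Big).
\]
This field satisfies (i) and has exponential tails.

\smallskip\noindent\emph{Proof of (iv).} Let $I_n(x)$ be the indicator of the event that $\mathsf d(y)\ge n$ for some $y\in B_{1000n}(x)$. Then $K^{6d^2}\le C+C\sum_nn^{6d^2}I_n$. The field $I_n$ has mean at most $Ce^{-cn}$ and range of dependence at most $Cn$. Split $B_{6R}$ into $Cn^d$ classes on which it is i.i.d. The Marcinkiewicz--Zygmund inequality gives, for $p\ge2$,
\[
\Big\|\sum_{B_{6R}}(I_n-\E[I_n])\Big\|_p\le C_p\,n^de^{-cn/p}R^{d/2}.
\]
For a suitable $C$, it follows that $\P[\sum_{B_{6R}}K^{6d^2}>CR^d]\le C_pR^{-dp/2}$ for all $p$. A union bound over integers $R$ produces $R_*$. The bound on $\max K$ follows from the bound on the sum, after increasing $R_*$ by a constant.

\smallskip\noindent\emph{Proof of (ii) and (iii).} For a bad $*$-cluster $A$, let $\hat A$ be the set of sites from which every infinite self-avoiding lattice path meets $A$. It has the same diameter as $A$. By the definition of $K$,
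\begin{equation}\label{e.fill}
z\in\hat A\quad\Longrightarrow\quad1+\operatorname{diam}\hat A\le K(z)/9.
\end{equation}
In particular, each $\hat A$ is contained in a maximal such set. Let $\cG$ be the complement of the union of the sets $\hat A$; its sites are good.

The set $\partial A$ of sites outside $\hat A$ that are $*$-adjacent to $A$ is connected in $\Z^d$, by a theorem of Kesten (see \cite{T}). Lattice paths enter and leave $\hat A$ through $\partial A$. If $\hat A$ is maximal, then $\partial A\subseteq\cG$. Indeed, the set of sites within distance one of $A$ is connected and avoids every other bad cluster $A_1$. If it met $\hat A_1$, it would be contained in $\hat A_1$, and we would have $\hat A\subsetneq\hat A_1$. With \eqref{e.fill}, this has two consequences.
\begin{itemize}
\item A lattice path from $z$ meets $\cG$ before leaving $B_{K(z)/9}(z)$.
\item A lattice path with endpoints in $\cG$ can be rerouted inside $\cG$, each new site being within distance $K(z)/9$ of some site $z$ of the original path.
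\end{itemize}

If $x$ and $y$ are adjacent good sites, then $S(y)$ contains a path of diameter larger than $N$ in $B_{3N}(x)$, and so meets $S(x)$. Hence all the $S(x)$, $x\in\cG$, lie in one infinite regular cluster $\cS$, and $\operatorname{dist}(x,\cS)\le K(x)/9+N\le K(x)$ for every $x\in\Z^d$.

If $z\in\cG$ lies in an open cluster of diameter larger than $2N$, then $z\in S(z)$. So $z$ and all the open edges at $z$ belong to $\cS$. Any connected graph of open edges that contains $x$ and has diameter larger than $K(x)$ contains such a site $z$. It therefore cannot be a finite open cluster, a regular cluster other than $\cS$, or a cell. This proves (ii) and the uniqueness of $\cS$.

Finally, let $n\ge K(x)$, so that $K/9\le n/8$ on $B_{2n}(x)$. From two points of $\cS\cap B_n(x)$, follow infinite paths of $\cS$ until they meet $\cG$, which happens inside $B_{9n/8}(x)$. Join the two sites reached by a lattice path in this box, and reroute it inside $\cG\cap B_{5n/4}(x)$. The components $S(\cdot)$ along the new path connect the two sites in $\cS\cap B_{2n}(x)$. This proves (iii). \qed

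\end{document}
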